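\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\lcm}{lcm}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\BB}{\mathfrak B}
\newcommand{\CC}{\mathfrak C}
\newcommand{\md}{\mathrm m}
\newcommand{\cl}{\mathrm{cl}}
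\newcommand{\UU}{\mathbf U}
\newcommand{\XX}{\mathbf X}
\newcommand{\JJ}{\mathbf J}
\newcommand{\ee}{\mathbf e}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\wR}{\widetilde R}
\newcommand{\wtimes}{\mathbin{\widehat\otimes}}

\title[Metaplectic Banach space representations]{Banach space representations of metaplectic covers of $\SL_2(\Qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that for $p\ge5$ an invariant lattice in an irreducible admissible unitary $p$-adic Banach space representation of a metaplectic cover of $\SL_2(\Qp)$ has finite length modulo $p$. For an absolutely irreducible genuine representation of the double cover the length is at most two. This is the analogue for covering groups of the conjecture of Colmez proved by Pa\v{s}k\={u}nas. The proof uses no Galois representations.
\end{abstract}
\maketitle
\tableofcontents

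\section{Introduction}

This paper is about $p$-adic representations of the metaplectic covers of $\SL_2(\Qp)$. Let $p\ge 5$ and let $n>1$ divide $p-1$. Let $G$ be the central extension of $\SL_2(\Qp)$ by the group $\mu$ of $n$-th roots of unity which is defined by the Hilbert symbol \cite{Ku}. Our coefficient field $L$ is finite over $\Qp$, and $\OO$, $\varpi$, $k$ denote its integers, a uniformizer and the residue field. We fix an injective character $\zeta:\mu\to\OO^\times$ and call a representation of $G$ \textit{genuine} if $\mu$ acts on it by $\zeta$.

\begin{thm}\label{main}
Let $\Pi$ be a genuine absolutely irreducible admissible unitary $L$-Banach space representation of $G$, and let $\Theta\subset\Pi$ be an open bounded $G$-invariant lattice. Then $\Theta/\varpi\Theta$ has finite length. More precisely, either
\begin{itemize}
\item[(i)] $\Theta\otimes_\OO\bar k$ has length at most $\lcm(2,n)$ and all its irreducible subquotients are supersingular, or
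\item[(ii)] $\Theta\otimes_\OO\bar k$ has length at most $2$ and none of its irreducible subquotients is supersingular.
\end{itemize}
\end{thm}

Here an irreducible admissible representation in characteristic $p$ is called \textit{supersingular} if the Hecke operator attached to $\diag(p,p^{-1})$ is nilpotent on its pro-$p$ Iwahori invariants. For the double cover the theorem says that the length never exceeds two.

\begin{cor}\label{GL2}
Let $\Pi$ be a genuine irreducible admissible unitary $L$-Banach space representation of $G$, or of Kubota's $n$-fold cover of $\GL_2(\Qp)$. Then every open bounded invariant lattice in $\Pi$ has finite length modulo $\varpi$.
\end{cor}

For the linear group $\GL_2(\Qp)$ the corresponding statement was conjectured by Colmez \cite{Col}. It was proved by Pa\v{s}k\={u}nas \cite{Pa} for $p\ge5$ and by Colmez, Dospinescu and Pa\v{s}k\={u}nas \cite{CDP} for all $p$, and it is what makes the $p$-adic local Langlands correspondence a bijection. Ban and Strauch \cite{BS} treated $\SL_2(\Qp)$ by restriction. Earlier work on covers concerns characteristic $p$ and $n=2$. Peskin \cite{Pe} described the irreducible admissible genuine representations up to the supersingular ones. Witthaus \cite{Wi1,Wi2} classified the irreducible genuine representations of the double cover of $\GL_2(\Qp)$, proved that the finitely generated admissible ones have finite length, and constructed a mod $p$ Montreal functor. To our knowledge no case of Theorem \ref{main} was known.

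\subsection{Projective envelopes}
We follow the central idea of \cite{Pa}. One takes a projective envelope $P$ in the category dual to that of locally admissible representations, and studies Banach space representations as modules over $E:=\End(P)$. The relevant $P$ is defined in \S\ref{proj}. Theorem \ref{main} is deduced from the following result.

\begin{thm}\label{ringI}
The ring $E$ embeds into a finite product of rings, each of which is finite over a central subring $\OO[[y_1,y_2,y_3]]$ and is an order in a central simple algebra of degree at most $\lcm(2,n)$.
\end{thm}

In \cite{Pa} the ring $E$ is computed by comparing it with Galois deformation rings. In \cite{CDP} a polynomial identity for $E$ is obtained from the theorem of Berger and Breuil \cite{BB}, which rests on $(\varphi,\Gamma)$-modules. Neither input is available for $G$.

\subsection{A sketch of proof}
The module $P$ is free over the Iwasawa algebra of a pro-$p$ Iwahori subgroup $I_1$. We attach to it spaces of ``overconvergent forms'' with a Hecke operator $\UU$, as Liu, Truong, Xiao and Zhao \cite{LTXZ} do for $\GL_2(\Qp)$. Eigenspaces of $\UU$ are $E$-modules, and they move in two-dimensional families, which we call sheets. Every generic classical eigenspace of positive non-critical slope lies on two sheets.

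The main new point is that these eigenspaces can be understood by varying the gluing in the amalgam $G=K_0*_IK_1$. Let $Q$ be a quotient of $P$ which is finite and free over $\OO[[I_1]]$. Each $I$-equivariant endomorphism of $Q$ deforms $Q$ to first order and so produces an element of $E$. The action of this element on eigenvectors is given by an explicit formula, Lemma \ref{formula}. It shows that classical eigenspaces are absolutely irreducible and that an eigenspace remembers its infinitesimal character. This is enough to run the infinite fern argument of Gouv\^ea and Mazur \cite{GM}, which enters \cite{Pa} on the Galois side through \cite{Ki}. We obtain three-dimensional families of $E$-modules of small dimension.

It remains to see that $E$ acts faithfully on these families. After passing to reflexive hulls they have no higher $I_1$-homology. Hence their ranks over an Iwasawa algebra can be read off from their coinvariants, and the ranks add up to that of $P$.

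\subsection{Organization}
In \S\ref{prelim} and \S\ref{modp} we develop the mod $p$ theory that we need, for all $n$. In \S\ref{proj} we study $P$. The eigenspaces are defined in \S\ref{eigen} and analysed in \S\ref{gluing}. The fern is in \S\ref{fern}. Theorem \ref{ringI} is proved in \S\ref{ring} and Theorem \ref{main} in \S\ref{banach}.

\subsection{A speculation}
We do not attach Galois parameters to $\Pi$. The number of variables in Theorem \ref{ringI} equals the relative dimension of deformation spaces of two-dimensional Galois representations of $\Qp$ with fixed determinant. One may hope that a $p$-adic Shimura correspondence explains this.

\section{Notation and Preliminaries}\label{prelim}

We normalize $\val(p)=1$ and put $q=|k|$. We use the following standard facts about $G$, see \cite{Ku}. The extension does not split. It splits over every maximal compact subgroup. The commutator of lifts of $\diag(a,a^{-1})$ and $\diag(b,b^{-1})$ is $(a,b)^{\pm2}$, where $(a,b)$ is the Hilbert symbol.

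Pro-$p$ subgroups of $\SL_2(\Qp)$ lift uniquely to $G$, and we identify them with their lifts. Let $U_i$ and $\bar U_i$ be the groups of upper and lower unipotent matrices with off-diagonal entry in $p^i\Zp$, and let $u$ be a topological generator of $U_0$. Let $H_1$ be the maximal pro-$p$ subgroup of the diagonal torus and $I_1:=\bar U_1H_1U_0$. Let $H\subset G$ be the preimage of the group of diagonal matrices with Teichm\"uller entries. It is abelian of exponent $p-1$. Put $I:=HI_1$ and
$$s_0=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad s_1=\begin{pmatrix}0&p^{-1}\\-p&0\end{pmatrix}.$$
Let $K_j$ be the preimage of the maximal compact subgroup generated by $s_j$ and the image of $I$. The action on the tree gives $G=K_0*_IK_1$.

Fix a splitting of $K_j$ and use it to regard $s_j$ as an element of $G$. Let $H^{(j)}$ be the intersection of its image with $H$. Indices of $s_j$ and $K_j$, and of $T_j$ and $Y_j$ below, are read modulo $2$. The elements $s_j^2$ are central in $G$, because $\SL_2(\Qp)$ is perfect. We put
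$$t:=s_0s_1,\qquad m:=n/\gcd(2,n),\qquad \epsilon:=\zeta(s_0^2s_1^2)^m .$$
Then $t$ lifts $\diag(p,p^{-1})$, the character $h\mapsto\zeta(tht^{-1}h^{-1})$ of $H$ has order $m$, and $2m=\lcm(2,n)<p$.

There is no non-zero finite dimensional smooth genuine representation of $G$. Indeed, its kernel would be open and normal, and so would map isomorphically onto $\SL_2(\Qp)$.

\subsection{The Hecke algebra}
Let $\HH_\OO$ be the Hecke algebra of $(\mu I_1,\zeta)$. It acts on the left on the $I_1$-invariants of genuine representations. It is generated by $H$ and by $T_j:=\sum_{g\in I_1s_jI_1/I_1}g$, and the alternating words in $T_0,T_1$ form a basis over $\OO[H]\otimes_{\OO[\mu]}\zeta$. The Bruhat decomposition in $K_j$ gives, for an $I_1$-invariant vector $v$,
\begin{equation}\label{bruhat}
s_j^{-1}T_jv=v+\sum_{h\in H^{(j)}}u_h\,s_j^{-1}hv,
\end{equation}
where $u_h\in U_0$ if $j=0$ and $u_h\in\bar U_1$ if $j=1$. With $c_j:=\sum_{h\in H^{(j)}}h$ we get
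\begin{equation}\label{relations}
T_jh=(s_jhs_j^{-1})T_j,\qquad T_j^2=c_jT_j+ps_j^2,\qquad c_0c_1=0 .
\end{equation}
For the last relation, suppose that a genuine character of $H$ is trivial on $H^{(0)}$ and on $H^{(1)}$. Then the two splittings agree over the Iwahori subgroup and glue to a splitting of $G$, which is impossible.

We put $\Phi:=(T_0T_1)^m$. In $\HH:=\HH_\OO\otimes k$ we put
$$T_j^*:=T_j-c_j,\qquad \Phi^*:=(T_1^*T_0^*)^m,\qquad \xi:=\Phi+\Phi^* .$$
We have $T_j^*h=(s_jhs_j^{-1})T_j^*$ and $T_jT_j^*=T_j^*T_j=0$. Hence $\Phi$ and $\Phi^*$ commute with $H$, and $\Phi\Phi^*=\Phi^*\Phi=0$.

\begin{lem}\label{centre}
The element $\xi$ is central, and $\HH$ is a finitely generated torsion free $k[\xi]$-module.
\end{lem}
\begin{proof}
Since $T_j^*hT_j=T_jhT_j^*=0$ for $h\in H$, we may remove stars one at a time to get $\Phi^*T_1=T_1^*\Phi$ and $T_0\Phi^*=\Phi T_0^*$. Therefore
$$\xi T_1=c_1\Phi+T_1^*\Phi=T_1\Phi=T_1\xi,\qquad T_0\xi=c_0\Phi+\Phi T_0^*=\Phi T_0=\xi T_0 .$$
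These formulas also show that $\xi$ sends a non-empty alternating word to the alternating word with the same first letter and $2m$ more letters. The second assertion follows by looking at the longest words.
\end{proof}

Let $\XX$ be the compact induction of $\zeta\bmod\varpi$ from $\mu I_1$ to $G$. It is a right $\HH$-module with $\XX^{I_1}=\HH$, and $\XX\otimes_\HH-$ is left adjoint to $V\mapsto V^{I_1}$.

\section{Representations modulo $p$}\label{modp}

From now on all representations of $G$ are genuine. The next proposition plays the role of Ollivier's theorem \cite{Ol}. For $n=2$ compare \cite{Wi1}. The use of modules over $k[[U_0]]$ is in the spirit of \cite{Em1}.

\begin{prop}\label{key}
Let $V$ be a smooth representation of $G$ over an algebraic extension of $k$, generated by a finite dimensional Hecke submodule $N\subset V^{I_1}$. Put $V^+:=\sum_{i\ge0}k[U_0]t^iN$. Then:
\begin{itemize}
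\item[(i)] $(V^+)^{U_0}=N$, and $t$ is locally nilpotent on $V/V^+$;
\item[(ii)] every non-zero subrepresentation of $V$ meets $N$ non-trivially;
\item[(iii)] $V$ is admissible, and its length is at most the length of $N$;
\item[(iv)] $v\equiv\epsilon^{-1}t^m\Phi^*v\pmod{(u-1)V^+}$ for all $v\in N$.
\end{itemize}
\end{prop}
\begin{proof}
Put $V_i:=k[U_0]t^iN$. By \eqref{bruhat},
$$N\subset k[U_0]s_0N\subset k[U_0]s_0k[\bar U_1]s_1N=V_1,$$
so the $V_i$ form an increasing sequence. Each $V_i$ is a torsion module over a power series ring in $u-1$ and is generated by $\dim N$ elements. Hence $\dim V_i^{U_0}\le\dim N$, and so $V_i^{U_0}=N$. Since $K_0N\subset V_1$, the Iwasawa decomposition shows that every vector is moved into $V^+$ by a power of $t$. This proves (i). A non-zero subrepresentation therefore meets $V^+$, hence meets $(V^+)^{U_0}$, which gives (ii).

By (ii), a simple submodule of $N$ generates an irreducible subrepresentation. The bound on the length follows by induction. By symmetry $V^-:=\sum_{i\ge0}k[\bar U_1]t^{-i}N$ contains $s_1N$ and satisfies $(V^-)^{\bar U_1}=N$. Both $V^+$ and $V^-$ are $I$-stable, by the Iwahori factorization, so they are admissible representations of $I$. The elements $t^i$ and $t^is_0$ represent $I\backslash G/I$, and each maps $N$ into $V^+$ or $V^-$. So $V=V^++V^-$ is admissible.

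Finally, \eqref{bruhat} gives $v\equiv s_0^{-1}T_0^*v\equiv s_0^{-1}s_1^{-1}T_1^*T_0^*v$ modulo $(u-1)V^+$. We have $s_0^{-1}s_1^{-1}=s_0^{-2}s_1^{-2}t$, and $t$ preserves $(u-1)V^+$. Iterating $m$ times gives (iv).
\end{proof}

On $V^{I_1}$ we have $T_0T_1=\sum_{g\in U_0/U_2}gt$. So (i) shows that $\Phi$ is nilpotent on $V^{I_1}/N$. In particular, an irreducible $V$ is supersingular if and only if $\Phi$ is nilpotent on $N$.

\begin{cor}\label{lfin}
A finitely generated admissible representation of $G$ on an $\OO$-torsion module has finite length.
\end{cor}
\begin{proof}
It is generated by a finite $\OO[I_1]$-submodule. Subquotients of admissible representations are admissible, so by d\'evissage we may assume that it is generated by one $I_1$-invariant vector killed by $\varpi$. Now apply Proposition \ref{key}.
\end{proof}

Let $\BB$ be the set of isomorphism classes of irreducible quotients of $\XX/(\xi^q-\xi)\XX$. By Lemma \ref{centre} and Proposition \ref{key} it is a finite set of admissible representations.

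\begin{prop}\label{ext}
Let $0\to\pi'\to\kappa\to\pi\to0$ be an exact sequence of smooth $\OO[G]$-modules with $\pi$ irreducible and admissible. If $\pi'\in\BB$ and $\pi\notin\BB$, then the sequence splits.
\end{prop}
\begin{proof}
Since $\pi\not\cong\pi'$, the representation $\kappa$ is killed by $\varpi$. We begin with two observations.

(a) \textit{If $\xi^q-\xi$ is injective on a non-zero finite dimensional $\HH$-module, then the module contains some $v\neq0$ with $F(\Phi)v=0$, where $F$ is an irreducible polynomial over $k$ of degree $>1$.} Suppose that $\Phi$ is nilpotent on the module. Then $\Phi^*$, $T_0^*$, $T_1^*$ are invertible, so $T_0=T_1=0$ and $\xi=(c_1c_0)^m=0$, a contradiction. So $\Phi$ is invertible on some non-zero $\Phi$-stable subspace. There $\xi=\Phi$, and (a) follows.

Following \cite{Em2}, we let $\Phi$ act on $\mathrm H^i(U_0,-)$ as $t^m$ followed by corestriction. This is compatible with long exact sequences and with the earlier meaning of $\Phi$. On $\mathrm H^1(U_0,V)=V/(u-1)V$ it is induced by $t^m$.

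(b) \textit{For every $F$ as in (a), $F(\Phi)$ is bijective on $\mathrm H^0(U_0,\pi')$ and $\mathrm H^1(U_0,\pi')$.} The representation $\pi'$ is generated by a module $N$ on which $\xi$ is a scalar $\lambda\in k$. We apply Proposition \ref{key}. The operator $\Phi$ is locally nilpotent on the cohomology of $\pi'/\pi'^+$. The space $\mathrm H^0(U_0,\pi'^+)=N$ is killed by $\Phi(\Phi-\lambda)$. Since $\Phi^*(\Phi^*-\lambda)$ kills $N$, part (iv) shows that $1-\epsilon^{-1}\lambda\Phi$ kills the image of $N$ in $\mathrm H^1(U_0,\pi'^+)$. It therefore kills the whole group, which is spanned by the images of the $t^iN$. This proves (b).

Choose $v\in\pi^{I_1}$ and $F$ as in (a). By (b) there is a unique lift $\tilde v\in\kappa^{U_0}$ with $F(\Phi)\tilde v=0$. By uniqueness it is fixed by $H_1$. For $i\ge1$ the operator $\Phi$ maps vectors fixed by $\bar U_{i+2m}H_1U_0$ to vectors fixed by $\bar U_iH_1U_0$. Since $\tilde v\in\Phi k[\Phi]\tilde v$, it follows that $\tilde v$ is fixed by $I_1$, and that $F(\xi)$ kills $\HH\tilde v$. By (a) and (b) we have $\pi'\cap\HH\tilde v=0$. By Proposition \ref{key} (ii), the subrepresentation generated by $\tilde v$ does not contain $\pi'$. It gives the splitting.
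\end{proof}

\section{Projective envelopes}\label{proj}

We use the formalism of \cite[\S2, \S4.2]{Pa}. By Corollary \ref{lfin} the category of locally admissible genuine representations of $G$ on $\OO$-torsion modules is locally finite. Let $J$ be an injective envelope of $\bigoplus_{\pi\in\BB}\pi$ in this category. By Proposition \ref{ext} and d\'evissage, all irreducible subquotients of $J$ lie in $\BB$.

Let $\CC$ be the category of Pontryagin duals of the objects with this last property. Put $P:=J^\vee$ and $E:=\End_\CC(P)$. Then $E$ is a compact ring, and $\Hom_\CC(P,-)$ is an equivalence between $\CC$ and the category of compact right $E$-modules, with inverse $-\wtimes_EP$.

Write $J$ as a direct sum of injective envelopes of the $\pi\in\BB$. Let $e\in E$ be the idempotent which cuts out the summands with $\pi$ supersingular. Put $\JJ:=J[\varpi]^{I_1}$.

\begin{lem}\label{JJ}
\begin{itemize}
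\item[(i)] The map $\XX\otimes_\HH\JJ\to J$ is injective.
\item[(ii)] Every non-zero $F\in k[\xi]$ is surjective on $\JJ$ with finite kernel.
\item[(iii)] Let $N$ be a finite dimensional $\HH\otimes\bar k$-module. The dimension of $\Hom_\HH(N,\JJ\otimes\bar k)$ is at most the length of $N$. If $\Phi$ is nilpotent on $N$, then $e$ acts on this space as $1$. If $N$ is simple and $\Phi$ is not nilpotent on it, then $e$ acts as $0$.
\end{itemize}
\end{lem}
\begin{proof}
The module $\JJ$ is a union of finite dimensional submodules $N$. Part (i) follows from Proposition \ref{key} (ii) applied to $\XX\otimes_\HH N$.

The kernel in (ii) is $\Hom_G(\XX/F\XX,J)$, and $\XX/F\XX$ is admissible of finite length. By Lemma \ref{centre}, $F$ is injective on $\XX^{I_1}$, hence on $\XX$. An element $v\in\JJ$ gives a map $\XX\to J$, whose image $V$ is admissible. Push out $0\to\XX\xrightarrow{F}\XX\to\XX/F\XX\to0$ along $\XX\to V$. We get an admissible representation containing $V$, to which $V\to J$ extends. Hence $v\in F\JJ$.

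In (iii) we may assume that $N$ is simple. Then $\XX\otimes_\HH N$ is zero or irreducible. The socle of $J[\varpi]\otimes\bar k$ is $\bigoplus_{\pi\in\BB}\pi\otimes\bar k$, and it is multiplicity free because $k$ is finite. The assertions follow.
\end{proof}

By (i), $\xi^q-\xi$ defines an endomorphism of the subrepresentation of $J$ generated by $\JJ$. Extend it to $J$ and let $x\in E$ be its dual. The endomorphism kills the socle of $J$, so $x$ lies in the radical of $E$. Thus $P$ is a compact module over
$$\Lambda:=\OO[[x]][[I_1]]\cong\OO[[\Zp\times I_1]] .$$
Since $p\ge5$, the group $I_1$ is $p$-valued and is a Poincar\'e group of dimension $3$ \cite{La}. So $\Lambda$ is a noetherian local domain of finite global dimension, and its Krull dimension is at most $5$.

For $\GL_2(\Qp)$, results like the next one are in \cite{EP} and \cite{HP}. The gluing construction in the proof goes back to \cite{Pa04}.

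\begin{prop}\label{free}
$P$ is a free $\Lambda$-module of finite rank $r$.
\end{prop}
\begin{proof}
Let $Q$ be a quotient of $P$ of finite length. For $j=0,1$ choose a surjection $F_j\to Q$, where $F_j$ is a finite free module over the $\zeta^{-1}$-part of $\OO[[K_j]]$ and both $F_j$ have the same rank. The restrictions of $F_0$ and $F_1$ to $I$ are isomorphic and projective. By the uniqueness of projective covers and the Krull--Schmidt theorem, there is an isomorphism between them compatible with the maps to $Q$. So $G=K_0*_IK_1$ acts on $F_0$, and $F_0\to Q$ is equivariant.

Since $F_0^\vee$ is admissible, $P\to Q$ factors through $F_0$. Every continuous map from $P$ to a finite $\OO[[I_1]]$-module factors through some $Q$, hence through a projective module. So $P$ is a projective compact $\OO[[I_1]]$-module. Its reduction modulo the maximal ideal of $\OO[[I_1]]$ is $\JJ^\vee$, which is finite and free over $k[[x]]$ by Lemma \ref{JJ} (ii). A lift of a basis is a basis of $P$ over $\Lambda$, by Nakayama's lemma.
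\end{proof}

\begin{cor}\label{topfg}
There is a topologically finitely generated closed subgroup $\Gamma\subset E^\times$ such that $\OO[[\Gamma]]\to E$ is surjective.
\end{cor}
\begin{proof}
Let $\mathfrak r$ be the radical of $E$. Then $(\mathfrak r/\overline{\mathfrak r^2})\wtimes_EP$ is a $\Lambda$-subquotient of $P$ killed by $x$. Its dual is admissible and semisimple, so $\mathfrak r/\overline{\mathfrak r^2}$ is finite. The ring $E/\mathfrak r$ is a finite product of finite fields of odd characteristic, so it is spanned by its units.
\end{proof}

\begin{lem}\label{H3}
We have $\mathrm H_i(I_1,Q)=0$ for all $Q$ in $\CC$ and all $i\ge3$.
\end{lem}
\begin{proof}
We may assume that $Q$ is irreducible and $i=3$. Then $\mathrm H_3(I_1,Q)=Q^{I_1}$ by Poincar\'e duality. The smooth vectors of $Q$ form a $G$-stable $k[[I_1]]$-submodule. It is finitely generated, hence finite dimensional, hence zero.
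\end{proof}

\section{Eigenvectors}\label{eigen}

We extend scalars to finite extensions $L'$ of $L$, with ring of integers $\OO'$, without further mention.

\subsection{Definitions}
The group $G$ acts on row vectors from the right. Put $\ee_0=(0,1)$, $\ee_1=(p,0)$ and $\ee_{j+2}=p\ee_j$. Then
$$\ee_jI_1=(1+p\Zp)\ee_j+\Zp\ee_{j+1},\qquad(\ee_j+z\ee_{j+1})s_j=\ee_{j-1}-pz\ee_j .$$
Let $w\in\OO'$. Let $W_j$ be the space of functions $f$ on $\ee_jI_1$ such that $f(\lambda v)=\lambda^wf(v)$ for $\lambda\in1+p\Zp$ and such that $f(z):=f(\ee_j+z\ee_{j+1})$ lies in $L'\langle z\rangle$. The group $I_1$ acts isometrically on $W_j$ by $(gf)(v)=f(vg)$. Modulo $p$ it acts by translations of $z$.

The same formula defines $g:W_{j-1}\to W_j$ for $g\in I_1s_jI_1$, and
\begin{equation}\label{contract}
(s_jf)(z)=f(-pz).
\end{equation}
We let $h\in H$ act on $W_j$ by $(hf)(v)=f(\lambda^{-1}vh)$, where $\ee_jh=\lambda\ee_j$. We identify $W_{2m}$ with $W_0$ using the coordinate $z$.

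For $Q$ in $\CC$ let $S_j(Q)$ be the Banach space of continuous $\OO[I_1]$-linear maps $Q\to W_j$, and put $S(Q):=S_0(Q)$. The group $H$ acts on it by conjugation. Define
$$A_j:S_{j-1}(Q)\to S_j(Q),\quad A_j\phi=\sum_{g\in I_1s_jI_1/I_1}g\circ\phi\circ g^{-1},\qquad\UU:=A_{2m}\cdots A_1 .$$
The operator $A_j$ involves only the action of $K_j$ on $Q$. The operator $\UU$ has norm at most $1$ and commutes with $H$.

\begin{defi}
A \textit{parameter} is a triple $\delta=(\chi,w,a)$, where $\chi$ is a genuine character of $H$, $w\in\OO'$ and $a\in L'^\times$. Let $\md_\delta$ be the kernel of $\UU-a$ on the eigenspace $S(P)[\chi]$. It is a right $E$-module. We call $\delta$ \textit{Fredholm} if $\UU-a$ is surjective on $S(P)[\chi]$ and $\md_\delta$ is finite dimensional.

An $E\otimes L'$-module is \textit{small} if either its dimension is at most $2m$ and $e$ acts as $1$, or its dimension is at most $2$ and $e$ acts as $0$.
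\end{defi}

\subsection{Classical parameters}
A parameter is \textit{classical} if $w$ is a non-negative integer. In that case each $W_j$ contains the space $V_w$ of homogeneous polynomials of degree $w$. The subspace $S^\cl(Q)$ of maps with values in $V_w$ does not depend on $j$. It is the space of $I_1$-invariants in a representation of $G$, and on it
$$A_j=T_j,\qquad\UU=p^{mw}\Phi .$$
The Hecke action of $H$ on $S^\cl(Q)\subset S(Q)$ differs from the action defined above by a character. We put $\md^\cl_\delta:=\md_\delta\cap S^\cl(P)$.

For a genuine character $\psi$ of $H$ and $b\in L'^\times$, let $N(\psi,b)$ be the $\HH_\OO\otimes L'$-module with one generator $v_0$ and relations $hv_0=\psi(h)v_0$ and $\Phi v_0=bv_0$. Then
\begin{equation}\label{homN}
\md^\cl_\delta=\Hom_{\HH_\OO}(N(\psi,b),S^\cl(P)),\qquad b=p^{-mw}a,
\end{equation}
where $\psi$ is a twist of $\chi$. We put $b':=\epsilon p^{2m}/b$.

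\begin{lem}\label{standard}
The vectors $v_j:=T_j\cdots T_1v_0$, for $1\le j\le2m$, form a basis of $N(\psi,b)$, and the eigenvalues of $\Phi$ are $b$ and $b'$. There is a finite set $\mathcal E\subset\bar L$, stable under $b\mapsto b'$, such that for $b\notin\mathcal E$ we have $b\neq b'$ and $N(\psi,b)$ is absolutely simple and isomorphic to some $N(\psi',b')$.
\end{lem}
\begin{proof}
By \eqref{relations} the $T_j$ are invertible in characteristic $0$. Define $v_j$ for all $j\in\mathbb Z$ by $v_j=T_jv_{j-1}$. By triangularity, the words which occur form a basis of the Hecke algebra over the group algebra of $H$. Right multiplication by $\Phi$ shifts this basis by $2m$. This gives the first claim, and $v_{j+2m}=bv_j$.

The $v_j$ with $j$ even are eigenvectors of $\Phi$ with eigenvalue $b$. Modulo their span, \eqref{relations} gives $T_0T_1v_j\equiv p^2s_0^2s_1^2v_{j-2}$ for odd $j$. So $\Phi$ acts on the quotient by $b'$.

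Assume $b\ne b'$. The group $H$ acts on $v_2,v_4,\dots,v_{2m}$ by distinct characters, and each $v_j$ generates the module. So $b'$ is the only eigenvalue of $\Phi$ on a proper non-zero submodule. If the submodule has dimension $d$, then $b'^d=(\det T_0\det T_1)^m$. The $T_j$ have only finitely many possible eigenvalues, so this confines $b$ to a finite set. Outside this set the module is absolutely simple. It contains an eigenvector of $H$ with $\Phi$-eigenvalue $b'$, so it is a quotient of some $N(\psi',b')$, which has the same dimension.
\end{proof}

We call $\delta$ \textit{generic} if it is classical and $p^{-mw}a\notin\mathcal E$. By \eqref{homN}, a generic $\delta$ has a generic \textit{companion}
$$\delta'=(\chi',w,a'),\qquad a'=\epsilon p^{2m(w+1)}/a\neq a,\qquad\md^\cl_{\delta'}\cong\md^\cl_\delta .$$
If this module is non-zero, then $0\le\val(a)\le2m(w+1)$.

\begin{lem}\label{classicality}
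Let $\delta$ be classical. If $\md_\delta^\cl$ is finite dimensional, then $\UU-a$ is surjective on $S^\cl(P)[\chi]$. If $\val(a)<2m(w+1)$, then $\UU-a$ is bijective on $S(P)/S^\cl(P)$, so that $\md_\delta=\md_\delta^\cl$.
\end{lem}
\begin{proof}
By Proposition \ref{free}, $S^\cl(P)[\chi]$ is dual to a finite free $\OO'[[x]][1/p]$-module, on which $\UU$ acts linearly. An endomorphism of such a module with finite dimensional cokernel is injective, and its dual is surjective. The second claim is Coleman's criterion \cite{Cole}: by \eqref{contract}, $s_j$ has norm at most $|p|^{w+1}$ on $W_{j-1}/V_w$.
\end{proof}

\subsection{Small eigenspaces}

\begin{lem}\label{weight0}
If $w=0$, then $\md^\cl_\delta$ has dimension at most $2m$. If moreover $0<\val(a)<2m$, then it is small.
\end{lem}
\begin{proof}
Let $N$ be the quotient of $\HH_\OO\otimes\OO'$ by the left ideal which annihilates $\md^\cl_\delta$. It is torsion free and $p$-adically separated, and $N[1/p]$ is a quotient of $N(\chi,a)$. So $N$ is free over $\OO'$ of rank at most $2m$. The reduction of the unit ball of $\md^\cl_\delta$ embeds into $\Hom_\HH(N\otimes\bar k,\JJ\otimes\bar k)$. If $0<\val(a)<2m$, then $\Phi$ is nilpotent on $N\otimes\bar k$ by Lemma \ref{standard}. We conclude by Lemma \ref{JJ} (iii).
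\end{proof}

\begin{lem}\label{ordinary}
Let $\delta$ be a parameter with $\val(a)=0$.
\begin{itemize}
\item[(i)] $\delta$ is Fredholm, $\dim\md_\delta\le1$, and $e$ acts on $\md_\delta$ as $0$.
\item[(ii)] If $\delta$ is generic, then its companion $\delta'$ is Fredholm, and there is an exact sequence $0\to\md_\delta\to\md_{\delta'}\to\md_{\delta''}$ with $\delta''=(\chi'',-2-w,\epsilon/a)$ for some $\chi''$. In particular, $\md_{\delta'}$ is small.
\end{itemize}
\end{lem}
\begin{proof}
Let $k'$ be the residue field of $\OO'$. By \eqref{contract}, the reduction of $\UU$ maps the reduction of the unit ball of $S(P)$ into the subspace of maps with values in the constants. This subspace is $\JJ\otimes k'$, and $\UU$ acts on it by $\Phi$. We have
$$(\Phi-\bar a)(\Phi^*-\bar a)=-\bar a(\xi-\bar a),$$
so $\Phi-\bar a$ is surjective by Lemma \ref{JJ} (ii). Hence $\UU-a$ is surjective.

The reduction of $\md_\delta$ embeds into $\Hom_\HH(N,\JJ\otimes\bar k)$, where $N$ is the $\HH\otimes\bar k$-module generated by $v_0$ with relations $hv_0=\chi(h)v_0$ and $\Phi v_0=\bar av_0$. By Lemma \ref{JJ} (iii) it is enough to show that $N$ is zero or simple. It is spanned by $v_j=T_j\cdots T_1v_0$ for $1\le j\le2m$. We claim that these vectors stay independent in every non-zero quotient. They stay non-zero, as $v_{2m}=\bar av_0$. Those of the same parity have distinct $H$-characters. So a linear relation would give an $H$-eigenvector $v$ proportional to both an even and an odd $v_j$. Then $T_iv=c_iv\ne0$ for $i=0$ and $i=1$, contradicting $c_0c_1=0$. This proves (i).

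For (ii), apply the first paragraph to $p^{-2m(w+1)}\UU$ on $S(P)/S^\cl(P)$, with the line spanned by $z^{w+1}$ in place of the constants. It shows that $\UU-a'$ is surjective on this quotient. It is surjective on $S^\cl(P)[\chi']$ by Lemma \ref{classicality}, because $\md^\cl_{\delta'}\cong\md^\cl_\delta=\md_\delta$. By Bol's identity, $\theta=(d/dz)^{w+1}$ is an $I_1$-equivariant map from weight $w$ to weight $-2-w$. Its kernel is $V_w$, it twists the action of $H$ by a character, and $\theta s_j=(-p)^{w+1}s_j\theta$. This gives the exact sequence.
\end{proof}

\subsection{Families}

\begin{prop}\label{sheet}
Let $\delta_0=(\chi,w_0,a_0)$ be Fredholm. Let $\cA$ be the affinoid algebra of a sufficiently small polydisc with coordinates $(w,a)$ around $(w_0,a_0)$. Then every $\delta=(\chi,w,a)$ in the polydisc is Fredholm, and the $\md_\delta$ are the fibres of a finite free $\cA$-module with a continuous action of $E$. The trace of this action takes values in the unit ball of $\cA$ and is constant modulo the maximal ideal of $\OO'$. If $\md_{\delta_0}$ is small, then so is every $\md_\delta$.
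\end{prop}
\begin{proof}
The definitions make sense over $\cA$. Write $P$ as a product of copies of $\OO[[I_1]]$, each generated by an $H$-eigenvector. Evaluation at these vectors identifies the space $S(P)[\chi]$ over $\cA$ with $S(P)[\chi]\wtimes\cA$. Given $i$, for a small enough polydisc the action of $I_1$ on $W_j$ is constant modulo $p^i$. Hence so are $\UU-a$ and the action of $E$.

Let $\sigma$ be a continuous section of $\UU-a$ at $\delta_0$. For large $i$ the operator $(\UU-a)\sigma$ is close to the identity. So $\UU-a$ is split surjective, and its kernel commutes with specialization. The map $1-\sigma((\UU-a)\sigma)^{-1}(\UU-a)$ identifies $\md_{\delta_0}\otimes\cA$ with the kernel, and it is close to the identity on that module. The last claim holds because the rank of $e$ is constant.
\end{proof}

We call this family the \textit{sheet} through $\delta_0$. We always take it so small that $\val(a)$ is constant on it.

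\section{Varying the gluing}\label{gluing}

Let $F\in\OO[x]$ be a distinguished polynomial, let $Q:=P/FP$, and let $\pr:P\to Q$ be the projection. By Proposition \ref{free}, $Q$ is finite and free over $\OO[[I_1]]$. Hence it is projective over $\OO[[I]]$ and $\OO[[K_j]]$. We regard $S(Q)$ as a subspace of $S(P)$ and obtain an exact sequence
\begin{equation}\label{SQ}
0\to S(Q)\to S(P)\xrightarrow{F}S(P)\to0 .
\end{equation}
If $\md_\delta$ is finite dimensional, we may choose $F$ so that it kills $\md_\delta$. Then $\md_\delta\subset S(Q)$. The snake lemma gives an injection
$$\partial:\md_\delta\to S(Q)[\chi]/(\UU-a),$$
which is bijective if $\delta$ is Fredholm.

We say that $\alpha\in E$ is \textit{attached} to $Y\in\End_{\OO[[I]]}(Q)$ if there are continuous $K_j$-equivariant maps $Y_j:P\to Q$, for $j=0,1$, such that
$$Y_0-Y_1=Y\circ\pr,\qquad Y_0\circ F=Y_1\circ F=\pr\circ\alpha .$$

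\begin{lem}\label{attached}
Every $Y$ has an element attached to it, and $1$ is attached to some $Y$.
\end{lem}
\begin{proof}
Let $K_0$ act diagonally on $Q\oplus Q$. Let $K_1$ act by the conjugate of the diagonal action under $\left(\begin{smallmatrix}1&Y\\0&1\end{smallmatrix}\right)$. The two actions agree on $I$, so we get an extension of $Q$ by $Q$ as $G$-modules. Its dual is admissible, so it lies in $\CC$. Since $P$ is projective, $\pr$ lifts to a $G$-equivariant map $(Y_0,\pr):P\to Q\oplus Q$. Then $Y_0$ is $K_0$-equivariant and $Y_1:=Y_0-Y\circ\pr$ is $K_1$-equivariant. The map $Y_0\circ F=Y_1\circ F$ is $G$-equivariant, so it lifts to some $\alpha\in E$.

For the second claim, choose $K_j$-equivariant retractions $\rho_j$ of $F:P\to P$ and put $Y_j=\pr\circ\rho_j$. Then $Y_0-Y_1$ vanishes on $FP$.
\end{proof}

For $\phi\in S(Q)$ put $\phi_j:=A_j\cdots A_1\phi$ and
$$D_Y\phi:=\sum_{j=1}^{2m}(-1)^jA_{2m}\cdots A_{j+1}(\phi_j\circ Y)\ \in S(Q).$$

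\begin{lem}\label{formula}
If $\alpha$ is attached to $Y$, then $\partial(\phi\alpha)\equiv D_Y\phi$ for all $\phi\in\md_\delta$. The same holds with $S^\cl$ and $\md_\delta^\cl$ in place of $S$ and $\md_\delta$.
\end{lem}
\begin{proof}
Since $Y_j$ is $K_j$-equivariant,
$$A_j(\phi_{j-1}\circ Y_j)=\phi_j\circ Y_j=\phi_j\circ Y_{j+1}+(-1)^j\phi_j\circ Y\circ\pr .$$
Applying this for $j=1,\dots,2m$ gives $\UU(\phi\circ Y_1)=(\UU\phi)\circ Y_1+D_Y\phi$. Hence $(\UU-a)(\phi\circ Y_1)=D_Y\phi$. But $\phi\circ Y_1$ is a preimage of $\phi\alpha$ under the map $F$ in \eqref{SQ}.
\end{proof}

The next proposition replaces the irreducibility theorem of \cite{BB}.

\begin{prop}\label{simple}
Let $\delta$ be generic, with $\md^\cl_\delta$ non-zero and finite dimensional. Then $\md_\delta^\cl$ is an absolutely simple $E\otimes L'$-module. If $\delta_1=(\chi_1,w,a_1)$ is generic of the same weight and $\md^\cl_{\delta_1}\cong\md^\cl_\delta$, then $a_1\in\{a,a'\}$.
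\end{prop}
\begin{proof}
The twists of $V_w$ by characters of $H$ are absolutely irreducible and pairwise non-isomorphic representations of $I$. The module $Q$ is finite and projective over $\OO[[I]]$. So by Burnside's theorem every $H$-equivariant endomorphism of $S^\cl(Q)$ is of the form $\phi\mapsto\phi\circ Y$ with $Y\in\End_{\OO[[I]]}(Q)\otimes L'$.

By Lemma \ref{standard}, the Hecke submodule generated by $\md^\cl_\delta$ is
$$N(\psi,b)\otimes\md^\cl_\delta=\bigoplus_{j=1}^{2m}T_j\cdots T_1\md^\cl_\delta,$$
and the last summand is $\md_\delta^\cl$. Take $Y$ to be zero on the other summands. Then $D_Y\phi=a\,\phi\circ Y$ for $\phi\in\md^\cl_\delta$. So $D_Y$ can be any linear map $\md^\cl_\delta\to S^\cl(Q)[\chi]$. Since $\partial$ is injective, Lemmas \ref{attached} and \ref{formula} show that every endomorphism of $\md_\delta^\cl$ is induced by an element of $E\otimes L'$.

If $a_1\notin\{a,a'\}$, then the Hecke submodules generated by $\md^\cl_\delta$ and $\md^\cl_{\delta_1}$ intersect trivially. We may then also take $Y$ to vanish on the second one. This gives an element of $E\otimes L'$ which acts as $1$ on $\md_\delta^\cl$ and as $0$ on $\md^\cl_{\delta_1}$.
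\end{proof}

\begin{prop}\label{casimir}
Let $\delta$ and $\delta_1$ be Fredholm parameters of weights $w$ and $w_1$. If $\md_\delta$ and $\md_{\delta_1}$ are non-zero and have the same trace, then $w_1\in\{w,-2-w\}$.
\end{prop}
\begin{proof}
Choose $F$ killing both modules. Put $\Psi_\delta(Y):=\tr(\partial^{-1}D_Y\mid\md_\delta)$. By Lemma \ref{formula} this is the trace on $\md_\delta$ of any element attached to $Y$. So $\Psi_\delta=\Psi_{\delta_1}$, and this linear form is non-zero by Lemma \ref{attached}.

Since $Q$ is finite and projective, there are $\OO[[I]]$-linear maps $\gamma:Q\to\OO[[I]]$ and $\beta:\OO[[I]]\to Q$ with $\Psi_\delta(\beta\gamma)\neq0$. Let $r_g$ be right multiplication by $g$ on $\OO[[I]]$. Consider the non-zero function $g\mapsto\Psi_\delta(\beta r_g\gamma)$ on $I_1$.

For $\phi\in\md_\delta$, the map $\phi_j$ is an $I$-equivariant map to a twist of $W_j$. Hence
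$$(\phi_j\circ\beta r_g\gamma)(v)=\gamma(v)\cdot g\,\phi_j(\beta(1)).$$
The map $\partial^{-1}$ is continuous, because the image of $\UU-a$ has finite codimension and is therefore closed. So our function is a finite sum of matrix coefficients $g\mapsto\ell(gf)$, with $f\in W_j$ and $\ell$ a continuous linear form. The representation $W_j$ is locally analytic. The Casimir element, suitably normalized, acts on functions of degree $w$ on the plane by $w(w+2)$. So our function is an eigenfunction of the Casimir element with this eigenvalue. The same argument applies to $\delta_1$, and therefore $w(w+2)=w_1(w_1+2)$.
\end{proof}

\begin{cor}\label{isolated}
Let $\delta_0$ be generic, with $\val(a_0)<2m(w_0+1)$ and $\md_{\delta_0}$ non-zero and finite dimensional. Then $\delta_0$ is Fredholm. On a sufficiently small sheet through $\delta_0$, no other point has the same trace as $\delta_0$.
\end{cor}
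\begin{proof}
The first claim is Lemma \ref{classicality}. A point with the same trace has weight $w_0$ by Proposition \ref{casimir}. It is then generic, and Proposition \ref{simple} applies.
\end{proof}

\section{The infinite fern}\label{fern}

For $1\le d\le2m$ let $\Sigma_d$ be the set of generic $\delta$ such that $0<\val(a)<2m(w+1)$ and $\md_\delta$ is small of dimension $d$. It is stable under passing to companions. Let $\OO_\delta$ be the ring of integers of the field of definition of $\delta$. Let
$$Z_d\subset\prod_{\delta\in\Sigma_d}\OO_\delta$$
be the closed $\OO$-subalgebra generated by the elements $\tau(\alpha):=(\tr(\alpha\mid\md_\delta))_\delta$, for $\alpha\in E$. It is reduced and $\OO$-flat, and $\Sigma_d$ is Zariski dense in its spectrum.

Since $d<p$, the map $\tau$ is a $d$-dimensional pseudocharacter in the usual sense. Pseudocharacters of the group $\Gamma$ of Corollary \ref{topfg} have noetherian universal deformation rings, whose generic fibres represent families of pseudocharacters over rigid spaces \cite{Ch}. Only finitely many residual pseudocharacters occur, because $E$ has finitely many simple modules. So $Z_d$ is a quotient of a finite product of such rings. In particular:
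\begin{itemize}
\item[$(*)$] Let $E\to\cA$ be a continuous, residually constant, $d$-dimensional pseudocharacter over a polydisc. If its specializations at a Zariski dense set of points factor through $Z_d$, then it factors through $Z_d$.
\end{itemize}

\begin{lem}\label{maps}
Let $\delta_0$ be classical and Fredholm, with $\val(a_0)>0$ and $\md_{\delta_0}$ small of dimension $d>0$. Then the trace of the sheet through $\delta_0$ factors through $Z_d$.
\end{lem}
\begin{proof}
The points of the sheet whose weight is a large positive integer lie in $\Sigma_d$, and they are Zariski dense. Apply $(*)$.
\end{proof}

\begin{prop}\label{dim3}
Every irreducible component of $\Spec Z_d[1/p]$ has dimension at least $3$.
\end{prop}
\begin{proof}
Choose $\delta_0\in\Sigma_d$ which lies on the component and is a regular point of $\Spec Z_d[1/p]$. Let $\mathcal Y$ be the rigid space attached to the component. By Lemma \ref{maps}, the sheets $\mathcal D$ through $\delta_0$ and $\mathcal D'$ through its companion $\delta_0'$ both map to $\mathcal Y$. The two centres have the same image. By Corollary \ref{isolated} both maps are quasi-finite at the centres, so $\dim\mathcal Y\ge2$. We take the sheets so small that no value of $a$ occurs on both, and that $w+w_1\neq-2$ for any two of their weights.

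Suppose that $\dim\mathcal Y=2$. A morphism of smooth rigid spaces of the same dimension which is quasi-finite at a point is finite and flat between suitable neighbourhoods. So the image of $\mathcal D'$ contains a neighbourhood of the image of $\delta_0$. Put $\delta=(\chi,w,a_0)$ with $w=w_0+p^i$. For large $i$ there is $\delta_1=(\chi',w_1,a_1)$ in $\mathcal D'$ with the same trace as $\delta$.

Proposition \ref{casimir} gives $w_1=w$. For large $i$ both $\delta$ and $\delta_1$ lie in $\Sigma_d$. Proposition \ref{simple} gives $a_1=a_0$ or $a_1=\epsilon p^{2m(w+1)}/a_0$. The first is excluded by our choice of sheets. The second is impossible because $\val(a_1)=2m(w_0+1)-\val(a_0)$.
\end{proof}

\section{The endomorphism ring}\label{ring}

Let $Z$ be the quotient of some $Z_d$ by a minimal prime. By Proposition \ref{simple}, $\tau$ is absolutely irreducible over $\Frac Z$. By \cite{Ro} there is a central simple algebra of degree $d$ over $\Frac Z$ and a homomorphism $\rho_Z$ from $E$ to it, whose image spans the algebra and whose reduced trace is $\tau$. Put $R_Z:=Z\rho_Z(E)$. Pairing with a basis under the trace form shows that $R_Z$ is finite over $Z$ and that $\rho_Z$ is continuous.

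Choose a subring $Z^0=\OO[[y_1,\dots,y_l]]$ over which $Z$ is finite. By Proposition \ref{dim3} we have $l\ge3$. Let $\wR_Z$ be the intersection of the localizations of $R_Z$ at the height one primes of $Z^0$. It is a ring, finite and reflexive over $Z^0$. Let $\wR_d$ be the product of the $\wR_Z$ over the minimal primes of $Z_d$, and let $\rho_d:E\to\wR_d$ be the natural map. We put
$$\wR:=\prod_{d=1}^{2m}\wR_d,\qquad\widetilde P:=\wR\wtimes_EP,\qquad\mathfrak a:=\ker(E\to\wR).$$
If $\md$ is a compact $E$-bimodule, then $\md\wtimes_EP$ is a $\Lambda$-module, with $x$ acting on $\md$ from the left.

\begin{lem}\label{conductor}
$\widetilde P$ is finitely generated over $\Lambda$, and $\rk_\Lambda\widetilde P+\rk_\Lambda(\mathfrak a\wtimes_EP)\le r$.
\end{lem}
\begin{proof}
We use an argument of Razmyslov, see \cite[Ch.~13]{MR}. Let $C$ be the Capelli polynomial which is alternating in $d^2$ variables $\alpha_1,\dots,\alpha_{d^2}$. It vanishes on central simple algebras of degree less than $d$, but not on those of degree $d$. In degree $d$ left multiplication by $\alpha$ has trace $d\tau(\alpha)$, so
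$$\sum_iC(\alpha_1,\dots,\alpha\alpha_i,\dots,\alpha_{d^2},\dots)=d\,\tau(\alpha)\,C(\alpha_1,\dots,\alpha_{d^2},\dots).$$

Let $\mathfrak c\subset E$ be the closed two-sided ideal generated by the values of $C$. As $d$ is a unit in $\OO$, the identity shows that $\rho_d(\mathfrak c)$ is a $Z_d$-module. It spans a non-zero ideal in each of the simple algebras. Hence it contains $c\wR_d$ for some non-zero divisor $c\in Z_d$.

Put $\mathfrak a_d:=\bigcap_{d'\le d}\ker\rho_{d'}$. Then $\mathfrak c\subset\mathfrak a_{d-1}$. So $\wR_d\cong c\wR_d$ embeds into $\mathfrak a_{d-1}/\mathfrak a_d$ as an $E$-bimodule. The functor $-\wtimes_EP$ is exact, and the lemma follows.
\end{proof}

\begin{lem}\label{l=3}
For every $Z$ we have $l=3$.
\end{lem}
\begin{proof}
Let $\md$ be a non-zero quotient ring of $\wR_Z$, of dimension $i$ over $Z^0$. We claim that the $\Lambda$-module $\md\wtimes_EP$ has Krull dimension at least $i+1$. If $i=0$ this holds because the module is infinite. If $i>0$, divide $\md$ by its largest finite $Z^0$-submodule and choose $c$ in the maximal ideal of $Z^0$ which is regular on the result. The cokernel of an injective endomorphism of a non-zero noetherian module has smaller Krull dimension \cite[Ch.~6]{MR}. So the claim follows by induction. For $\md=\wR_Z$ it gives $l+2\le5$.
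\end{proof}

The next proof is a form of the acyclicity lemma of Peskine and Szpiro.

\begin{prop}\label{acyclic}
We have $\mathrm H_i(I_1,\widetilde P)=0$ for $i>0$. Hence $\rk_\Lambda\widetilde P=\rk_{\OO[[x]]}\widetilde P_{I_1}$.
\end{prop}
\begin{proof}
Fix $Z$ and put $\mathbf H_i(\md):=\mathrm H_i(I_1,\md\wtimes_EP)$ for bimodule subquotients $\md$ of $\wR_Z$. We first show that these groups are finitely generated over $Z^0$. If $\md$ is finite, they are finite, by admissibility. If $c$ is regular on $\md$, then $\mathbf H_i(\md)/c$ embeds into $\mathbf H_i(\md/c)$. The claim follows by induction on the dimension and Nakayama's lemma.

By Lemma \ref{conductor} the groups $\mathbf H_i(\wR_Z)$ are also finitely generated over $\OO[[x]]$, and the two actions commute. So they have dimension at most $2$ over $Z^0$, which is a regular ring of dimension $4$. They are therefore killed by two coprime non-zero elements $f_1,f_2$ of the maximal ideal.

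Since $\wR_Z$ is reflexive, $f_1,f_2^2$ is a regular sequence on it. The long exact sequences show that $f_2^2$ kills $\mathbf H_*(\wR_Z/f_1)$ and give surjections
$$\mathbf H_{i+2}\bigl(\wR_Z/(f_1,f_2^2)\bigr)\twoheadrightarrow\mathbf H_{i+1}(\wR_Z/f_1)\twoheadrightarrow\mathbf H_i(\wR_Z).$$
For $i>0$ the first group vanishes by Lemma \ref{H3}. The formula for the rank follows by taking coinvariants of a finite free resolution of $\widetilde P$.
\end{proof}

\begin{prop}\label{extend}
Let $\delta$ be generic of weight $0$. Then every $\phi\in\md_\delta^\cl$ extends along $P\to\widetilde P$ to a continuous $I_1$-invariant linear form on $\widetilde P$.
\end{prop}
\begin{proof}
We may assume that $\md^\cl_\delta\neq0$. It is absolutely simple, by Lemma \ref{weight0} and Proposition \ref{simple}. It suffices to find a non-zero continuous map of right $E$-modules $\ell:\wR\to\md^\cl_\delta$. Indeed, such maps form a right $\wR$-module, so their values $\ell(1)$ form a non-zero submodule of $\md^\cl_\delta$. Every $\phi$ is then of the form $\ell(1)$, and $\alpha\otimes v\mapsto\ell(\alpha)(v)$ extends it. Passing to the companion if necessary, we may assume that $0\le\val(a)<2m$. Then $\md^\cl_\delta=\md_\delta$.

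Suppose that $\val(a)>0$. By Lemma \ref{weight0}, $\delta$ lies in some $\Sigma_d$, so it defines a point $Z\to L'$ of some $Z$. The algebra $\wR_Z\otimes_ZL'$ is non-zero and finite dimensional. By the Cayley--Hamilton identity, the elements of $E\otimes L'$ which annihilate $\md_\delta$ become nilpotent in it. So each of its simple quotients as a right $E\otimes L'$-module is $\md_\delta$.

Suppose that $\val(a)=0$. By Lemma \ref{ordinary}, the sheet through $\delta$ is a character $\lambda:E\to\cA$. Let $\delta_1$ be a generic point of this sheet. By Lemma \ref{ordinary} (ii) and Lemma \ref{maps}, the trace of $\md_{\delta_1'}$ factors through $Z_1$ or $Z_2$. It equals either $\lambda_{\delta_1}$ or $\lambda_{\delta_1}+\tr\md_{\delta_1''}$, where $\delta_1''=(\chi'',-2-w_1,\epsilon/a_1)$.

There is a Zariski dense set of $\delta_1$ for which the same alternative and the same $\chi''$ occur. The parameter $\delta_1''$ depends analytically on $(w_1,a_1)$. So, if the polydisc was chosen small enough, the modules $\md_{\delta_1''}$ form a family over $\cA$ by Proposition \ref{sheet}. By $(*)$ we obtain a map $Z\to\cA$, for some $Z$, such that $\lambda$ is a constituent of the image of $\tau$. Then $\lambda$ kills the kernel of this pseudocharacter, so it extends to a $Z$-linear homomorphism $R_Z\to\cA$. Let $B$ be its image.

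The ring $B$ is a commutative domain, finite over $Z^0$. By Corollary \ref{isolated} we have $\dim B[1/p]\ge2$. By Lemma \ref{l=3}, the kernel $\mathfrak p$ of $Z^0\to B$ has height at most $1$. Hence $\wR_Z$ and $R_Z$ have the same localization at $\mathfrak p$. So the finite $B$-module $\wR_Z\otimes_{R_Z}B$ is not torsion, and all its fibres are non-zero. The fibre at $\delta$ gives the required map $\ell$.
\end{proof}

\begin{lem}\label{dense}
The linear forms $\phi\in\md^\cl_\delta$, for $\delta$ generic of weight $0$, have no common kernel on $P_{I_1}$.
\end{lem}
\begin{proof}
The module $P_{I_1}$ is free of rank $r$ over $\OO[[x]]$. Put $M:=P_{I_1}[1/p]$, a free module over the principal ideal domain $\mathcal R:=\OO[[x]][1/p]$. The transpose of $\UU$, which we denote by the same letter, is an $\mathcal R$-linear automorphism of $M$. By Lemma \ref{weight0}, $\det(\UU-a)\neq0$ for all $a\in\bar L$.

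Let $v\neq0$ lie in the common kernel. Then $v\in f(\UU)M$ for every separable polynomial $f$ over $L$ with no root in $\mathcal E$. Choose saturated $\UU$-stable submodules $M_1\subset M_2$ with $v\in M_2\setminus M_1$, such that $\bar M:=M_2/M_1$ becomes irreducible over $\Frac\mathcal R$. The image $\bar v$ of $v$ lies in $f(\UU)\bar M$, and $\mathcal R[\UU]\bar v$ has finite codimension in $\bar M$. So $\dim_L\bar M/f(\UU)\bar M$ is bounded independently of $f$.

On the other hand, $\UU$ has an eigenvalue on each of the infinitely many closed fibres of $\bar M$, and a given $a$ occurs on only finitely many fibres. So $\UU-a$ has non-zero cokernel on $\bar M\otimes\bar L$ for infinitely many $a$. This is a contradiction.
\end{proof}

\begin{thm}\label{faithful}
The map $E\to\wR=\prod_Z\wR_Z$ is injective.
\end{thm}
\begin{proof}
By Proposition \ref{extend} and Lemma \ref{dense}, the map $P_{I_1}\to\widetilde P_{I_1}$ is injective. Proposition \ref{acyclic} gives $\rk_\Lambda\widetilde P\ge r$. By Lemma \ref{conductor}, $\mathfrak a\wtimes_EP$ is a torsion submodule of the free $\Lambda$-module $P$. So it is zero, and $\mathfrak a=0$.
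\end{proof}

Together with Lemma \ref{l=3}, this proves Theorem \ref{ringI}.

\section{Banach space representations}\label{banach}

We use the theorem of Dospinescu and Schraen \cite{DS}. It says that the endomorphism algebra of an irreducible admissible $L$-Banach space representation of a $p$-adic Lie group is finite dimensional over $L$, and equals $L$ if the representation is absolutely irreducible. The idea of combining it with Kaplansky's theorem is from \cite{CDP}.

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to bound the length of $\Theta/\varpi\Theta$ for all sufficiently large $L$. So we may assume that the eigenvalues of $\xi$ on $(\Theta/\varpi\Theta)^{I_1}$ lie in $k$. Then the irreducible subrepresentations of $\Theta/\varpi^i\Theta$ lie in $\BB$, and $\Theta/\varpi^i\Theta$ embeds into a power of $J$. Hence $\Theta^d:=\Hom_\OO(\Theta,\OO)$ lies in $\CC$.

Put $\md:=\Hom_\CC(P,\Theta^d)[1/p]$. By \cite[Prop.~4.18, 4.19]{Pa}, $\md$ is a simple $E[1/p]$-module whose endomorphism ring is opposite to that of $\Pi$. By \cite{DS} this ring is $L$.

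The annihilator of $\md$ in $E$ is a prime ideal. By Theorem \ref{faithful} it contains $\ker\rho_Z$ for some $Z$. Let $d$ be the degree of the corresponding central simple algebra. The image of $E[1/p]$ in $\End_L(\md)$ is a primitive ring satisfying the standard identity of degree $2d$. By Kaplansky's theorem \cite[Ch.~13]{MR} it is a central simple algebra of degree at most $d$. Since $\End(\md)=L$, we get $\dim_L\md\le d$.

Under the equivalence of \S\ref{proj}, $\Theta^d/\varpi\Theta^d=(\Theta/\varpi\Theta)^\vee$ corresponds to the reduction of a lattice in $\md$. So $\Theta/\varpi\Theta$ has length at most $d$.

The trace of the idempotent $\rho_Z(e)$ is an integer, which may be computed at a point of $\Sigma_d$ lying on $Z$. Since the module at that point is small, either $\rho_Z(e)=1$ and $d\le2m$, or $\rho_Z(e)=0$ and $d\le2$. In the first case all irreducible subquotients of $\Theta/\varpi\Theta$ are supersingular, and in the second case none is.
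\end{proof}

\begin{proof}[Proof of Corollary \ref{GL2}]
By \cite{DS} and the proof of \cite[Cor.~4.21]{Pa}, $\Pi$ becomes a finite direct sum of absolutely irreducible representations over a finite extension of $L$. So we may assume that $\Pi$ is absolutely irreducible. For $G$ we are done.

Let $G'$ be the cover of $\GL_2(\Qp)$. Its centre acts on $\Pi$ by a character, and together with $G$ it generates an open normal subgroup of finite index in $G'$. So $\Pi|_G$ is admissible and contains an irreducible closed subrepresentation. This subrepresentation has finitely many $G'$-translates. Their sum is closed, by admissibility, and so equals $\Pi$. Hence $\Pi|_G$ has finite length, and the case of $G$ applies.
\end{proof}

\end{document}
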